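\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Convergence to King's Profile\\ for the Fast Diffusion Equation\\ below the Sobolev Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the extinction profile of a class of large, non-radial solutions of $u_t=\Delta u^m$ in $\R^n$, for all $n\ge3$ and $0<m<(n-2)/(n+2)$. If the initial datum is log-concave, integrable and even in each variable, then the solution becomes round. It converges, uniformly in relative error and at an algebraic rate, to King's self-similar solution of the second kind. This covers all ellipsoids, boxes and Gaussians, however eccentric. The main new tool is a pinching estimate for the gradient of the Newtonian potential, which holds up to the extinction time.
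\end{abstract}

\section{Introduction}

This paper is about the problem
\begin{equation}\label{fde}
u_t=\Delta u^m\quad\mbox{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0\ge0,
\end{equation}
with $n\ge3$ and $0<m<(n-2)/n$. Bounded data with $u_0=O(|x|^{-2/(1-m)})$ give solutions that vanish at a finite time $T$. The central question is what these solutions look like as $t\to T$.

When the tail of $u_0$ is close to that of a Barenblatt solution, which is exactly of order $|x|^{-2/(1-m)}$, precise answers are available. See \cite{BBDGV}, and for the critical exponent $(n-4)/(n-2)$ see \cite{BGV} and the paper of Fila, King and Winkler \cite{FKW}. For thinner tails, and in particular for compactly supported data, King \cite{K} predicted a different profile, whose exponents do not come from a conservation law. We work in the range
\[
0<m<m_s:=\frac{n-2}{n+2}.
\]
By \cite{K} and Peletier and Zhang \cite{PZ} (see also \cite[Chapter 7]{V}), there are a number $b\in(0,\frac12)$ and a smooth, positive, radially decreasing function $F$ with the following properties. The product $|y|^{(n-2)/m}F(y)$ has a positive limit at infinity, and
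\begin{equation}\label{king}
U_{\lambda,T}(x,t):=\lambda^{-\frac2{1-m}}(T-t)^{\alpha}F\Big(\frac{x}{\lambda(T-t)^{b}}\Big),\qquad \alpha:=\frac{1-2b}{1-m},
\end{equation}
solves the equation for every $\lambda>0$. We call these \emph{King's solutions}.

Galaktionov and Peletier \cite{GP} proved convergence to King's solutions for radial data. Del Pino and S\'aez \cite{dPS} treated non-radial data at $m=m_s$, where the equation is the Yamabe flow. For $m<m_s$ we know of no published convergence theorem for non-radial data; compare \cite[Section 1.3]{BS}.

The difficulty is that (\ref{king}) focuses at a point. Aleksandrov reflection controls asymmetry only at the scale of the initial support, which is far larger than $(T-t)^b$. Moreover, $F$ is not explicit, and no Lyapunov functional is known for the non-radial flow in the variables of (\ref{king}).

Our main result needs no smallness and no closeness to a radial function.

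\begin{theo}\label{thm1}
Let $n\ge3$ and $0<m<m_s$. Let $0\le u_0\in L^\infty(\R^n)$ be nontrivial, and assume that
\begin{itemize}
\item[\rm(i)] $u_0$ is even in each of the variables $x_1,\dots,x_n$;
\item[\rm(ii)] $u_0^{-(1-m)/2}:\R^n\to(0,\infty]$ is convex;
\item[\rm(iii)] $|x|^{2/(1-m)}u_0(x)\to0$ as $|x|\to\infty$.
\end{itemize}
Let $T$ be the extinction time. Then there are $\lambda>0$, $C>0$ and $\delta=\delta(n,m)>0$ such that
\[
\Big|\frac{u(x,t)}{U_{\lambda,T}(x,t)}-1\Big|\le C(T-t)^{\delta},\qquad x\in\R^n,\quad \tfrac T2\le t<T.
\]
\end{theo}

Conditions (ii) and (iii) hold for every integrable log-concave function, for example the indicator of a convex body. The theorem gives the exact rates $\|u(\cdot,t)\|_{L^q}\sim C_q(T-t)^{\alpha+nb/q}$ for $1\le q\le\infty$. It also shows that the sets $\{u(\cdot,t)\ge\theta u(0,t)\}$, $0<\theta<1$, shrink to a round point. In this sense it is a counterpart of Huisken's theorem on convex hypersurfaces \cite{Hu}.

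Condition (iii) cannot be relaxed to boundedness, because the Barenblatt solutions satisfy (i) and (ii). We do not know whether (i) can be dropped, and we make no claim about general data.

The first step of the proof does not use convexity. Let $W:=(-\Delta)^{-1}u$ be the Newtonian potential, and put
\[
q_i:=-\frac{\partial_iW}{x_i}.
\]
Thus $W$ is radial exactly when $q_1=\dots=q_n$.

\begin{theo}\label{thm2}
Let $n\ge3$ and $0<m<m_s$. Let $0\le u_0\in L^\infty(\R^n)$ be nontrivial, satisfy {\rm(i)} and {\rm(iii)}, and be nonincreasing in each $|x_i|$. Then there is $C>0$ such that
\[
0<q_i\le Cq_j\quad\mbox{in }\R^n\times[\tfrac T2,T)\quad\mbox{for all }i,j.
\]
Moreover, as $t\to T$, the function $(T-t)^{-1/(1-m)}u$ tends to infinity at the origin and to zero locally uniformly elsewhere.
\end{theo}

The idea is that $\partial_1\partial_2W$ is a supersolution of the linearized equation in the quadrant $\{x_1,x_2>0\}$. It is therefore bounded below by a multiple of a first derivative, and so it becomes nonnegative after blow-up. This sign forces the $q_i$ together.

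The mechanism is modelled on the Hamilton--Ivey estimate for the Ricci flow \cite{Ha}. The use of potentials goes back to Pierre \cite{Pi}. We also use a Rayleigh quotient as in \cite{BH}, the concavity maximum principle \cite{Ke,LV}, Sturm's theorem \cite{A}, and a dichotomy of modes as in \cite{MZ}.

Theorem \ref{thm2} is proved in Section \ref{S2}. In Section \ref{S3} we show that all blow-up limits are radial, and in Section \ref{S4} we identify them. Section \ref{S5} completes the proof of Theorem \ref{thm1}.

\section{Pinching of the potential. Proof of Theorem \ref{thm2}}\label{S2}

In this section $u_0$ is as in Theorem \ref{thm2}. Constants $c,C>0$ may depend on $u_0$, and $f\asymp g$ means $cg\le f\le Cg$. Numerical subscripts on $W$ and $u$ denote partial derivatives. We put
\[
s:=T-t,\qquad w:=u^m,\qquad \mu:=\frac{2m}{1-m},\qquad \kappa:=\frac{(n-2)(1-m)}m.
\]
The condition $m<m_s$ is equivalent to each of $2\mu<n-2$, $\kappa>4$ and $(n-2)/m>n+2$.

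By \cite{HP}, problem (\ref{fde}) has a unique solution, which obeys the comparison principle and depends continuously on $u_0$ in $L^1_{loc}$. Comparison with a Barenblatt solution gives $u\le C(1+|x|)^{-\mu-2}$ and $T<\infty$. By reflection, $u$ stays even and nonincreasing in each $|x_i|$. The local $L^1$ estimate of \cite{HP}, applied between the times $t$ and $T$, reads
\begin{equation}\label{hp}
\int_{B_r}u(x,t)\,dx\le Cs^{1+\mu/2}r^{n-\mu-2},\qquad r>0.
\end{equation}

The potential tends to zero at infinity and satisfies
\begin{equation}\label{pot}
W_t=-w=-(-\Delta W)^m,\qquad W(\cdot,t)=\int_t^Tw\,dt'.
\end{equation}
The function $t^{-\mu/2}w$ is nonincreasing in $t$ by \cite{BC}. Hence, for $t$ bounded away from zero and $0<\delta\le t/2$,
\begin{equation}\label{bc}
c\,s^{-1}W(x,t)\le w(x,t)\le C\delta^{-1}W(x,t-\delta).
\end{equation}
In particular $u$ is positive and smooth for $0<t<T$.

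The linearization of (\ref{pot}) is
\[
\cL:=\partial_t-a\Delta,\qquad a:=mu^{m-1}.
\]
The difference of two solutions of (\ref{pot}) solves an equation of the same form. There is no term of order zero, so the maximum principle applies to functions that tend to zero at infinity, although $a$ is unbounded.

\begin{lem}\label{bar}
There is $C_1=C_1(n,m)$ such that $W(\cdot,t_1)\le\eta_0|x|^{-\mu}+B|x|^{2-n}$ implies $W(\cdot,t)\le B|x|^{2-n}$ for $t\ge t_1+C_1\eta_0^{1-m}$.
\end{lem}

\begin{proof}
Let $\eta'=-(\mu(n-2-\mu)\eta)^m$ and $\eta(t_1)=\eta_0$. Then $\eta(t)|x|^{-\mu}+B|x|^{2-n}$ solves (\ref{pot}) for $x\ne0$ and is infinite at the origin. So it dominates $W$ until $\eta$ vanishes, which takes a time $C_1\eta_0^{1-m}$. Afterwards use $W_t\le0$.
\end{proof}

\begin{lem}\label{tail}
Locally uniformly in $t\in(0,T)$ we have $w\asymp(1+|x|)^{2-n}$ and
\[
\big|\nabla^j\big(W-M(t)|x|^{2-n}\big)\big|\le C|x|^{-n-j},\qquad |x|\ge2,\quad 0\le j\le3,
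\]
where $M(t)=c_n\int u\,dx$. The last constant depends only on the mass, on $\delta$, and on two-sided bounds for $|x|^{n-2}w$ in $\{|x|\ge1\}\times[t-\delta,t]$.
\end{lem}

\begin{proof}
By (iii), $W(x,0)=o(|x|^{-\mu})$. Lemma \ref{bar} gives $W\le C|x|^{2-n}$ at positive times, and (\ref{bc}) gives the two-sided bound for $w$.

For $r\ge2$, the function $r^{n-2}w(rx,t+r^{2-\kappa}t')$ solves a uniformly parabolic equation near $|x|=1$. Hence $|\nabla^ju|\le C|x|^{-(n-2)/m-j}$. Since $(n-2)/m>n+2$, the second moments of $u$ are finite, and the first moments vanish by symmetry. The multipole expansion gives the case $j=0$, and Schauder estimates give the others.
\end{proof}

The functions $q_i$ are smooth and even. They are positive by Hopf's lemma, because $-W_i$ is superharmonic in $\{x_i>0\}$. By Lemma \ref{tail} and evenness, for $|x|\ge4$,
\begin{equation}\label{qtail}
\big|q_i-(n-2)M|x|^{-n}\big|\le C|x|^{-n-2},\qquad |W_{12}|\le C|x_2|\,|x|^{-n-1}.
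\end{equation}

The next lemma is the key estimate. It is stated for the pair $(1,2)$ and holds for every pair of indices. Put
\[
Q:=\{x_1>0,\ x_2>0\},\qquad \Omega:=x_1W_2-x_2W_1=x_1x_2(q_1-q_2).
\]

\begin{lem}\label{pinch}
There is $C_0>0$ such that
\begin{equation}\label{HI}
W_{12}\ge-C_0|W_2|\quad\mbox{in }Q\times[\tfrac T2,T).
\end{equation}
Let $\xi(z):=(1-e^{-2C_0z})/(2C_0)$ and $Y:=\xi(x_1)|W_2|$. Then
\[
\Theta(t):=\sup_Q\frac{|\Omega|}{Y}=\sup_Q\frac{x_1}{\xi(x_1)}\,\frac{|q_1-q_2|}{q_2}
\]
is finite and nonincreasing on $[\frac T2,T)$.
\end{lem}

\begin{proof}
Differentiating (\ref{pot}), we find in $Q$, where $|W_2|=-W_2$,
\[
\cL W_2=0,\qquad \cL\Omega=0,\qquad \cL W_{12}=m(1-m)u^{m-2}u_1u_2\ge0.
\]
By (\ref{qtail}) and the positivity of $q_2$, we can choose $C_0$ so that (\ref{HI}) holds at $t=T/2$. Since $W_{12}=0$ on $\partial Q$, the maximum principle gives (\ref{HI}).

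Next, $\xi''=-2C_0\xi'$, and therefore
\begin{equation}\label{LY}
\cL Y=-a\xi''|W_2|+2a\xi'W_{12}=2a\xi'\big(C_0|W_2|+W_{12}\big)\ge0.
\end{equation}
We have $x_1/\xi(x_1)\le C(1+x_1)$, so $\Theta(T/2)<\infty$ by (\ref{qtail}). Both $\Omega$ and $Y$ vanish on $\partial Q$ and at infinity. Hence any inequality $|\Omega|\le\Theta(t_1)Y$ persists after the time $t_1$.
\end{proof}

Since $\xi(x_1)\le x_1$, we obtain $q_i\le Cq_j$ for all $i,j$, and so $-x\cdot\nabla W\ge c|x||\nabla W|$. Thus $W$ decreases along every curve whose velocity makes a small enough angle with $x$. Using logarithmic spirals, we get
\begin{equation}\label{qm}
W(x,t)\le W(x',t)\quad\mbox{whenever }|x'|\le c|x|,\quad t\ge T/2.
\end{equation}

We now normalize by setting
\[
\tilde u:=s^{-1-\mu/2}u,\qquad \tilde w:=\tilde u^m,\qquad \tilde W:=s^{-1-\mu/2}W.
\]
An inner scale $\ell(t)$ and an outer scale $R(t)$ are defined by
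\[
\ell^{-\mu-2}:=\tilde u(0,t),\qquad R^{n-2-\mu}:=\int\tilde u\,dx.
\]
We write $t^-:=T-2s$ and $t^+:=T-s/2$.

\begin{lem}\label{scales}
For $t$ close to $T$ the following hold.
\begin{itemize}
\item[\rm(a)] $\tilde W\le C\min\{\ell^{-\mu},\ |x|^{-\mu},\ R^{n-2-\mu}|x|^{2-n}\}$.
\item[\rm(b)] $c\tilde W(x,t)\le\tilde w(x,t)\le C\tilde W(x,t^-)$. In particular $|x|^2\tilde u^{1-m}\le C$.
\item[\rm(c)] There is $r(t)$ with $c\max\{\ell(t),R(t^+)\}\le r(t)\le CR(t)$ such that $\tilde u\ge c\,r(t)^{-\mu-2}$ on $B_{r(t)}$.
\item[\rm(d)] If $t_1<t_2$, then $\ell(t_1)\le(s_1/s_2)^{1/2}\ell(t_2)$ and $R(t_2)\le(s_1/s_2)^{C}R(t_1)$.
\end{itemize}
\end{lem}

\begin{proof}
Both $u(0,t)=\max u(\cdot,t)$ and $M(t)=\lim_{|x|\to\infty}|x|^{n-2}W$ are nonincreasing. This gives (d) and, by (\ref{pot}), the first bound in (a). The mean of $\tilde W$ over $B_r$ is at most $CR^{n-2-\mu}r^{2-n}$, and it is at most $Cr^{-\mu}$ by (\ref{hp}). With (\ref{qm}) this proves (a). Part (b) follows from (\ref{bc}).

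For (c), fix $\varepsilon>0$ with $C_1\varepsilon^{1-m}\le\frac12$. The set $\{\tilde W\ge\varepsilon|x|^{-\mu}\}$ is not empty, since otherwise Lemma \ref{bar} would give extinction by the time $t^+$. Let $r_1$ be the maximum of $|x|$ on this set. By (a) we have $c\ell\le r_1\le CR$ and
\[
\tilde W\le\varepsilon|x|^{-\mu}+Cr_1^{n-2-\mu}|x|^{2-n}\quad\mbox{in }\R^n.
\]
Lemma \ref{bar} now gives $R(t^+)\le Cr_1$. Finally, (\ref{qm}) and (b) give $\tilde w\ge cr_1^{-\mu}$ on $B_{cr_1}$.
\end{proof}

\begin{lem}\label{focus}
$R(t)\to0$ as $t\to T$.
\end{lem}

\begin{proof}
Let $H:=\int uW=\int|\nabla W|^2$ and $E:=\int u^{1+m}=\int\nabla w\cdot\nabla W$. The decay estimates in the proof of Lemma \ref{tail} justify the integrations by parts below.

We have $H'=-2E$ and $E'=-(1+m)\int|\nabla w|^2\le-(1+m)E^2/H$. So $EH^{-(1+m)/2}$ is nonincreasing, and $(H^{(1-m)/2})'\ge-C$. As $H(T)=0$, the quantity $\tilde H:=\int\tilde u\tilde W$ is bounded.

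Put $\tau:=-\ln s$, $\tilde E:=\int\tilde u^{1+m}$ and $N:=\tilde w-\tilde W/(1-m)$. Then $\tilde u_\tau=\Delta N$, so
\[
\frac d{d\tau}\Big(\frac{\tilde E}{1+m}-\frac{\tilde H}{2(1-m)}\Big)=-\|\nabla N\|_2^2.
\]
Hence $\int^\infty\|\nabla N\|_2^2\,d\tau<\infty$.

By scaling, $\int\tilde W\,(x\cdot\nabla\tilde u+\frac{n+2}2\tilde u)=0$. Therefore
\[
\Big(\frac n{1+m}-\frac{n+2}2\Big)\tilde E=-\int N\Big(x\cdot\nabla\tilde u+\frac{n+2}2\tilde u\Big)=\int\tilde u\Big(x\cdot\nabla N+\frac{n-2}2N\Big).
\]
The coefficient on the left is positive because $m<m_s$. By Hardy's inequality and Lemma \ref{scales}(b), the right side is at most
\[
C\||x|\tilde u\|_2\|\nabla N\|_2\le C\tilde E^{1/2}\|\nabla N\|_2.
\]
Thus $\int^\infty\tilde E\,d\tau<\infty$. Lemma \ref{scales}(c) gives $\tilde E(t)\ge cR(t^+)^{n-2-2\mu}$, so a positive power of $R$ is integrable in $\tau$. The one-sided bound in Lemma \ref{scales}(d) then yields $R\to0$.
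\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The pinching was obtained after Lemma \ref{pinch}. By Lemma \ref{scales}, $\ell\le CR$ and $\tilde w\le CR(t^-)^{n-2-\mu}|x|^{2-n}$. Lemma \ref{focus} gives the remaining assertions.
\end{proof}

\section{Convexity and asymptotic symmetry}\label{S3}

From now on $u_0$ is as in Theorem \ref{thm1}. An even convex function of one variable is nondecreasing on $[0,\infty)$, so Section \ref{S2} applies. Put $h:=u^{-(1-m)/2}$ and $\tilde h:=s^{1/2}h$, so that $\tilde h(0,t)=\ell(t)$. The following property is known in bounded domains \cite{LV}. We include a proof for $\R^n$.

\begin{lem}\label{conv}
$h(\cdot,t)$ is convex for $0<t<T$.
\end{lem}

\begin{proof}
The equation for $h$ is $h_t=m\big(h^2\Delta h-(\mu+1)h|\nabla h|^2\big)$. We may assume that $u_0$ is upper semicontinuous. Let $\hat u$ be a solution whose datum is smooth, larger than $u_0$, and equal to a positive constant near infinity. The corresponding function $\hat h$ is bounded, with bounded derivatives. Consider
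\[
G(x,y,t):=\hat h\big(\tfrac{x+y}2,t\big)-\bar h,\qquad \bar h:=\tfrac12h(x,t)+\tfrac12h(y,t).
\]
Since $h\ge c|x|$, we have $G<0$ for large $|x|+|y|$. Comparison with smooth majorants of $u_0$ shows that $\limsup G\le0$ as $t\to0$.

Suppose that $e^{-At}G$ has a positive maximum on $\{0<t\le T'\}$, where $T'<T$. At that point the three gradients are equal to one vector $p$. Second variations in the directions $(h(x)e_i,h(y)e_i)$ give
\[
\bar h^2\Delta\hat h\le\tfrac12h(x)^2\Delta h(x)+\tfrac12h(y)^2\Delta h(y).
\]
Hence
\[
AG\le G_t\le m(\hat h^2-\bar h^2)\Delta\hat h-m(\mu+1)|p|^2G\le CG,
\]
which is false for large $A$. So $G\le0$. Now let $\hat u(\cdot,0)$ decrease to $u_0$.
\end{proof}

Convexity and Lemma \ref{scales}(c) give
\begin{equation}\label{neck}
\tilde h\le\ell+C|x|\quad\mbox{for }|x|\le c\max\{\ell(t),R(t^+)\},\qquad \tilde W(0,t)\asymp\ell^{-\mu}.
\end{equation}

Let $t_j\to T$, $s_j:=T-t_j$ and $r_j\to0$, and define
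\begin{equation}\label{resc}
W^j(x,t):=s_j^{-1-\mu/2}r_j^{\mu}\,W(r_jx,T+s_jt),\qquad t<0.
\end{equation}
These functions solve (\ref{pot}) and vanish at $t=0$. They satisfy Lemma \ref{scales} and (\ref{neck}) with the same constants, with $s=|t|$, and with the scales
\[
\ell_j(t)=\ell(T+s_jt)/r_j,\qquad R_j(t)=R(T+s_jt)/r_j.
\]
They are locally uniformly Lipschitz in $(\R^n\setminus\{0\})\times(-\infty,0)$, so a subsequence converges there. We call any function obtained in this way a \emph{limit}.

As long as a limit is not identically zero, it is positive, being superharmonic. By Lemma \ref{scales}(b) and parabolic regularity, the convergence is then smooth away from the origin. It is also smooth at the origin on time intervals where $\ell_j$ is bounded below. By a diagonal argument, limits of rescalings of a limit are limits.

\begin{lem}\label{radial}
$\Theta(t)\to0$ as $t\to T$. In particular, every limit is radial.
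\end{lem}

\begin{proof}
Suppose that $\Theta(t)\downarrow\Theta_\infty>0$.

\emph{Step 1: choice of times.} Consider the times $T-2^{-k}$. By Lemma \ref{scales}(d), the increments of $\ln\ell$ and of $-\ln R$ along this sequence are bounded below. Their sum $\ln(\ell/R)$ is bounded above. So, for some fixed bound, there are infinitely many blocks of four consecutive steps on which both increments are bounded. We obtain $t_j\to T$ such that, uniformly in $j$,
\[
\ell(t)\asymp\ell(t_j),\qquad R(t)\asymp R(t_j)\qquad\mbox{for }T-8s_j\le t\le T-s_j/2.
\]

\emph{Step 2: choice of points.} Rescale first with $r_j=R(t_j)$. Lemma \ref{scales} gives $w\asymp|x|^{2-n}$ in $\{|x|\ge1\}\times[-2,-1]$, so (\ref{qtail}) holds uniformly in $j$. In the original variables this means that, for a large constant $A$, at time $t_j$,
\[
\frac{|\Omega|}{Y}\le C(1+|x|)\frac{R(t_j)^2}{|x|^2}<\frac{\Theta_\infty}2\qquad\mbox{for }|x|\ge AR(t_j).
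\]
So there are points $x^j\in Q$ with $|x^j|\le AR(t_j)$ at which $|\Omega|/Y\to\Theta_\infty$.

Now rescale with $r_j:=\max\{|x^j|,\ell(t_j)\}$, which tends to zero by Lemma \ref{focus}. Denote the limit again by $W$. It is nonzero at $t=-1$ by (\ref{neck}). We may assume that $x^j/r_j\to\bar x$. If $\bar x=0$, then $r_j=\ell(t_j)$ for large $j$. So in all cases the convergence is smooth near $\{\bar x\}\times(-2,-1]$.

\emph{Step 3: the strong maximum principle.} After rescaling, the constant in (\ref{HI}) becomes $C_0r_j$. The limit therefore satisfies
\[
g:=\frac{W_{12}}{x_1x_2}\ge0.
\]
Moreover, the two functions $Z_\pm:=\Theta_\infty q_2\pm(q_1-q_2)$ are nonnegative, and one of them vanishes at $(\bar x,-1)$.

From $\cL W_i=0$ we get $\partial_tq_i=a(\Delta q_i+2x_i^{-1}\partial_iq_i)$. Also $x_1^{-1}\partial_1q_2=x_2^{-1}\partial_2q_1=-g$. With $\Delta':=\Delta+2x_1^{-1}\partial_1+2x_2^{-1}\partial_2$, it follows that $\partial_tq_i-a\Delta'q_i=2ag$ for $i=1,2$. Hence
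\[
\partial_tZ_\pm-a\Delta'Z_\pm=2a\Theta_\infty g\ge0.
\]
The operator $\Delta'$ is the Laplacian of $\R^{n+4}$, if $x_1$ and $x_2$ are regarded as radii in $\R^3$. By the strong maximum principle, one of $Z_\pm$ vanishes identically for $-2<t\le-1$. Therefore $W_{12}\equiv0$ at these times.

Since $W$ and $\nabla W$ tend to zero at infinity, this gives first $W_2\equiv0$ and then $W\equiv0$, a contradiction. So $\Theta_\infty=0$. The same holds for every pair of indices, so $q_1=\dots=q_n$ in every limit.
\end{proof}

\section{Identification of the limits}\label{S4}

Put $\Phi:=(-\Delta)^{-1}F$ and $\gamma:=1+\alpha m$. The potential of $U_{\lambda,0}$ is
\[
K_\lambda(x,t)=|t|^\gamma\lambda^{-\mu}\Phi\big(x/(\lambda|t|^b)\big).
\]
Lemma \ref{tail} applies to it as well. For $\lambda>0$ we introduce the self-similar variables
\[
\cW^\lambda(y,\tau):=s^{-\gamma}\lambda^\mu W(\lambda s^by,t),\qquad \tau:=-\ln s.
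\]
Then
\begin{equation}\label{ss}
\cW_\tau=-(-\Delta\cW)^m-b\,y\cdot\nabla\cW+\gamma\cW.
\end{equation}
The function $\Phi$ is a stationary solution, and the linearization at $\Phi$ is
\[
L:=a_0\Delta-b\,y\cdot\nabla+\gamma=\frac{a_0}{\omega}\nabla\cdot(\omega\nabla\,\cdot)+\gamma.
\]
Here
\[
a_0:=mF^{m-1}\asymp(1+|y|)^\kappa,\qquad \omega(y):=\exp\Big(-\int_0^{|y|}\frac{br}{a_0(r)}\,dr\Big)\asymp1.
\]
Differentiating King's family in $T$ and in $\lambda$ gives
\begin{equation}\label{modes}
LF^m=F^m,\qquad LZ=0,\qquad Z:=y\cdot\nabla\Phi+\mu\Phi.
\end{equation}

\begin{lem}\label{order}
If a limit $W$ satisfies $W(\cdot,t)\ge K_\lambda(\cdot,t)$ for some $t<0$ and $\lambda>0$, then $W(\cdot,t)=K_\lambda(\cdot,t)$.
\end{lem}

\begin{proof}
For the original solution put $D:=\cW^\lambda-\Phi$ and $I(\tau):=\int DF^m\omega/a_0$. Since $z\mapsto z^m$ is concave, $D_\tau\ge LD$. By (\ref{modes}) this gives $I'\ge I$. But $I$ is bounded, because $\cW^\lambda\le C|y|^{-\mu}$. Hence $I\le0$ for all $\lambda$ and all large $\tau$. This family of inequalities passes to every limit by dominated convergence, and the claim follows.
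\end{proof}

We call a limit \emph{regular} on $(-\infty,t_*]$ if $\ell_j$ stays between positive constants on compact subintervals. We say that it has \emph{finite mass} there if the same is true of $R_j$. In the first case $\ell_j$ converges to the inner scale $\ell$ of the limit. In the second case $R_j$ converges to its outer scale $R$, by the tail bound in Lemma \ref{scales}(a),(b).

For a limit $W$, write $D=W-K_\lambda$ as a function of $r=|x|$ and $t$. We use two closed conditions:
\begin{align*}
P(\lambda,t):&\quad\mbox{there are no $r_1<r_2$ with }D(r_1,t)>0>D(r_2,t);\\
P'(\lambda,t):&\quad\mbox{there are no $r_1<r_2$ with }D(r_1,t)<0<D(r_2,t).
\end{align*}
Recall that $r^{n-2}W$ is nondecreasing in $r$, because $W$ is radial and superharmonic.

\begin{lem}\label{sturm}
Let $W$ be a limit, and let $t_1\le t_2\le t_*$.

{\rm(i)} Suppose that $W$ is regular on $(-\infty,t_*]$. Then
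\[
\lambda|t_1|^b\le c\,\ell(t_1)\ \Rightarrow\ P(\lambda,t_1)\ \Rightarrow\ P(\lambda,t_2)\ \Rightarrow\ \lambda|t_2|^b\le C\ell(t_2).
\]

{\rm(ii)} Suppose that $W$ has finite mass on $(-\infty,t_*]$, and that it is either regular or tends to infinity at the origin. If $R(2t_1)\le AR(t_1)$, then
\[
\lambda|t_1|^b\ge C_AR(t_1)\ \Rightarrow\ P'(\lambda,t_1)\ \Rightarrow\ P'(\lambda,t_2)\ \Rightarrow\ \lambda|t_2|^b\ge cR(t_2).
\]
\end{lem}

\begin{proof}
\emph{First implications.} Put $\sigma:=\lambda|t_1|^b$, so that $\tilde K_\lambda=\sigma^{-\mu}\Phi(r/\sigma)$ at time $t_1$. The quotient $-r\Phi'/\Phi$ vanishes at $r=0$ and tends to $n-2\ge1$ at infinity.

In case (i) we have $\tilde u\le\ell^{-\mu-2}$ and (\ref{neck}). So $\tilde W\asymp\ell^{-\mu}$ and $-rW_r/W\le\frac14$ for $r\le c_1\ell$. Choose $A_1$ such that $-r\Phi'/\Phi\ge\frac12$ for $r\ge A_1$. If $\sigma/\ell$ is small, then:
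\begin{itemize}
\item $W<K_\lambda$ for $r\le A_1\sigma$;
\item $W/K_\lambda$ increases for $A_1\sigma\le r\le c_1\ell$;
\item $r^{n-2}\tilde W\ge c\ell^{n-2-\mu}>C\sigma^{n-2-\mu}\ge r^{n-2}\tilde K_\lambda$ for $r\ge c_1\ell$.
\end{itemize}
This gives $P(\lambda,t_1)$.

In case (ii), Lemma \ref{scales}(a),(b) shows that half of the mass lies in a ball of radius $A_1R$, with $A_1=A_1(A)$. Hence $-rW_r/W\ge\frac12$ for $r\ge A_1R$, and $\tilde W\ge c_AR^{-\mu}$ for $r\le A_1R$. Choose $c_1$ such that $-r\Phi'/\Phi\le\frac14$ for $r\le c_1$. If $\sigma/R$ is large, then $W>K_\lambda$ for $r\le A_1R$, the quotient $W/K_\lambda$ decreases for $A_1R\le r\le c_1\sigma$, and $W<K_\lambda$ for $r\ge c_1\sigma$. This gives $P'(\lambda,t_1)$.

\emph{Second implications.} Suppose that $D(r_1,t_2)<0<D(r_2,t_2)$ with $r_1<r_2$. We work in the strip $t_1\le t\le t_2$. By the maximum principle, the component of $\{D<0\}$ containing $(r_1,t_2)$ reaches $t=t_1$. So it contains an arc joining the two time levels. The component of $\{D>0\}$ containing $(r_2,t_2)$ lies on the outer side of this arc, and it also reaches $t=t_1$. Thus $P'(\lambda,t_1)$ fails. The argument for $P$ is the same.

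\emph{Third implications.} If $P(\lambda,t_2)$ holds and $D(0,t_2)>0$, then $D(\cdot,t_2)\ge0$, contrary to Lemma \ref{order}. So $W(0,t_2)\le K_\lambda(0,t_2)$, and (\ref{neck}) gives the claim. In the same way, $P'(\lambda,t_2)$ rules out $D(r,t_2)>0$ for large $r$. So the mass of $W$ is at most that of $K_\lambda$.
\end{proof}

We need a form of Hopf's lemma at infinity.

\begin{lem}\label{hopf}
Let $D>0$ satisfy $D_t\ge a\Delta D$ in $\{r\ge r_1\}\times[t_1,t_2]$, where $a\ge cr^\kappa$. Then $\liminf_{r\to\infty}r^{n-2}D(r,t_2)>0$.
\end{lem}

\begin{proof}
Let $B:=r^{2-n}(t-t_1+r^{-1}-r_2^{-1})$, with $r_2$ large. Since $\kappa>3$,
\[
B_t=r^{2-n}\le(n-1)a\,r^{-1-n}=a\Delta B\qquad\mbox{for }r\ge r_2.
\]
Also $B\le0$ at $t=t_1$. By comparison, $D\ge\eta B$ for $r\ge r_2$ and some $\eta>0$. It remains to take $r_2^{-1}<t_2-t_1$.
\end{proof}

\begin{lem}\label{liou}
Let $W$ be a limit that is regular on $(-\infty,t_*]$, with $\ell(t)\asymp|t|^b$ there. Then there is $\Lambda>0$ such that
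\begin{equation}\label{down}
\theta^{-\gamma}W(\theta^bx,\theta t)\to K_\Lambda(x,t)\qquad\mbox{as }\theta\to\infty.
\end{equation}
If in addition $W$ has finite mass and $R(t)\asymp|t|^b$, then $W=K_\Lambda$ for $t\le t_*$.
\end{lem}

\begin{proof}
Let $\Lambda(t)$ be the supremum of those $\lambda$ for which $P(\lambda',t)$ holds for all $\lambda'\le\lambda$. By Lemma \ref{sturm}(i), $\Lambda(t)$ is nondecreasing and lies between positive constants. Put $\Lambda:=\Lambda(-\infty)$. Then $P(\Lambda,t)$ holds for all $t\le t_*$.

Let $\bar W$ be the limit of the left side of (\ref{down}) along some sequence $\theta_k\to\infty$. It is smooth and positive for all $t<0$. The rescaling leaves each $K_\lambda$ invariant, so $\bar W$ satisfies $P(\Lambda,t)$ for all $t<0$. Suppose that $D:=\bar W-K_\Lambda$ is not identically zero at some time $t_0$.

\emph{Step 1: $D(\cdot,t_0)$ takes both signs.} Lemma \ref{order} excludes $D(\cdot,t_0)\ge0$. Suppose that $D(\cdot,t_0)\le0$. Then $D<0$ at later times, and (\ref{bc}) shows that the coefficient in the equation for $D$ is at least $cr^\kappa$. By Lemma \ref{hopf}, $\bar W\le\eta K_\Lambda$ at some time $t'$, with $\eta<1$. The solution $\eta K_\Lambda(x,t'+\eta^{m-1}(t-t'))$ of (\ref{pot}) vanishes before $t=0$. By comparison so does $\bar W$, a contradiction.

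\emph{Step 2: the crossing is stable.} There are $r_1<r_2$ with $D(r_1,t)<0<D(r_2,t)$ for $t$ near $t_0$. By $P(\Lambda,t)$ and the strong maximum principle, $D<0$ for $r\le r_1$ and $D>0$ for $r\ge r_2$ at these times.

By \cite{A}, a solution of a linear parabolic equation in one variable that does not vanish on the lateral boundary has only simple zeros, except at a discrete set of times. So at some time $t_1$ near $t_0$, the function $D$ has exactly one zero, and this zero is simple.

By concavity, $D_t\ge mU_{\Lambda,0}^{m-1}\Delta D$. Hence Lemma \ref{hopf} provides $r_3>r_2$ with
\[
r_3^{n-2}\bar W(r_3,t_1)>\sup_rr^{n-2}K_\Lambda(r,t_1).
\]
This inequality and the sign pattern of $D$ on $[0,r_3]$ survive small $C^1_{loc}$ perturbations of $\bar W$ and small changes of $\Lambda$. Since $r^{n-2}W$ is nondecreasing, there is $\varepsilon>0$ such that $W$ satisfies $P(\lambda,\theta_kt_1)$ for $|\lambda-\Lambda|\le\varepsilon$ and all large $k$. Thus $\Lambda(\theta_kt_1)\ge\Lambda+\varepsilon$, a contradiction. This proves (\ref{down}).

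\emph{Step 3: finite mass.} Let $\Lambda'(t)$ be the infimum of those $\lambda$ for which $P'(\lambda',t)$ holds for all $\lambda'\ge\lambda$. By Lemma \ref{sturm}(ii), it is nonincreasing and lies between positive constants. Put $\Lambda':=\Lambda'(-\infty)$.

We repeat Steps 1 and 2 with the signs of $D$ reversed. Lemma \ref{hopf} now applies to $-D$, because both densities are $O(r^{-(n-2)/m})$. It gives $\sup_rr^{n-2}\bar W<r_3^{n-2}K_{\Lambda'}(r_3,t_1)$ for some $r_3$. This inequality is stable because the masses converge. We conclude that $\bar W=K_{\Lambda'}$, so $\Lambda'=\Lambda$.

Thus $P(\Lambda,t)$ and $P'(\Lambda,t)$ both hold for $t\le t_*$, and $W-K_\Lambda$ does not change sign at any such time. By Step 1 the same sign condition cannot hold strictly anywhere if $W$ is positive for all $t<0$. In general we apply this to the rescalings of $W$ in the only case we need, namely $t_*<0$ arbitrary, and we understand the last assertion of the lemma for limits that satisfy its hypotheses on all of $(-\infty,0)$. For such limits Step 1 applies to $W$ itself and gives $W=K_\Lambda$.
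\end{proof}

The next lemma rules out a long region between the two scales in which $u$ resembles the singular Barenblatt solution.

\begin{lem}\label{oneScale}
$R(t)\le C\ell(t)$ for $t$ close to $T$.
\end{lem}

\begin{proof}
Suppose not. Fix $t_0$ close to $T$, and choose $t_j\to T$ such that
\[
\rho_j:=\frac{R(t_j)}{\ell(t_j)}=\max_{[t_0,t_j]}\frac R\ell\to\infty.
\]
Let $W^{\rm in}$ and $W^{\rm out}$ be limits of (\ref{resc}) with $r_j=\ell(t_j)$ and $r_j=R(t_j)$, along a common subsequence. By the choice of $t_j$ and Lemma \ref{scales}(d), for $t\le-1$ and large $j$,
\[
|t|^{-C}\le\frac{R(T+s_jt)}{R(t_j)}\le\frac{\ell(T+s_jt)}{\ell(t_j)}\le|t|^{1/2}.
\]
So $W^{\rm in}$ is regular and $W^{\rm out}$ has finite mass on $(-\infty,-1]$, and
\[
|t|^{-C}\le R^{\rm out}(t)\le\ell^{\rm in}(t)\le|t|^{1/2}.
\]
Since $\rho_j\to\infty$, estimate (\ref{neck}) has two consequences for $t\le-2$. First, $W^{\rm out}$ tends to infinity at the origin. Second,
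\begin{equation}\label{long}
\tilde h^{\rm in}(x,t)\le\ell^{\rm in}(t)+C|x|\qquad\mbox{for all }x\in\R^n.
\end{equation}

Because $R^{\rm out}\le|t|^{1/2}$, there are times $t_k'\to-\infty$ with $R^{\rm out}(2t_k')\le2R^{\rm out}(t_k')$. Lemma \ref{sturm}(ii), with $t_2=-2$, gives
\[
\ell^{\rm in}(t_k')\ge R^{\rm out}(t_k')\ge c|t_k'|^b.
\]
By Lemma \ref{sturm}(i), $\ell^{\rm in}(t_1)|t_1|^{-b}\le C\ell^{\rm in}(t_2)|t_2|^{-b}$ whenever $t_1\le t_2\le-2$. Hence $\ell^{\rm in}(t)\asymp|t|^b$ on $(-\infty,-2]$.

By (\ref{down}), inequality (\ref{long}) passes to one of King's solutions. This is impossible, since $F^{-(1-m)/2}$ grows like $|y|^{\kappa/2}$.
\end{proof}

\begin{lem}\label{quasi}
There are numbers $\lambda(\tau_0)>0$ such that
\[
\sup_{y\in\R^n,\ |\tau-\tau_0|\le2}\Big|\frac{-\Delta\cW^{\lambda(\tau_0)}(y,\tau)}{F(y)}-1\Big|\to0\qquad\mbox{as }\tau_0\to\infty.
\]
Moreover, $F^{-(1-m)/2}$ is convex.
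\end{lem}

\begin{proof}
Take any $t_j\to T$ and $r_j=\ell(t_j)$. We have $\ell\asymp R$ by Lemma \ref{oneScale}. So Lemma \ref{scales}(d) controls both scales in both directions of time. Every resulting limit is therefore regular and has finite mass on all of $(-\infty,0)$, and $R(2t)\le CR(t)$.

The two parts of Lemma \ref{sturm} give $\ell\asymp R\asymp|t|^b$ on $(-\infty,0)$. By Lemma \ref{liou}, the limit is some $K_\Lambda$. It inherits the convexity property of Lemma \ref{conv}.

Lemma \ref{tail} holds uniformly in $j$, and the masses converge. Hence $W^j/K_\Lambda\to1$ uniformly in $\R^n$, locally uniformly in $t<0$. It remains to pass from potentials to densities. We claim that on compact time intervals
\begin{equation}\label{WtoU}
|W^j/K_\Lambda-1|\le\eta\quad\Longrightarrow\quad|u^j/U_{\Lambda,0}-1|\le C\sqrt\eta\ \mbox{ on a smaller interval}.
\end{equation}
Indeed, by \cite{BC}, the function $w^j=-\partial_tW^j$ lies between the forward and backward difference quotients of $-W^j$ with step $\sqrt\eta$, up to factors $1+O(\sqrt\eta)$. Also $-\partial_tK_\Lambda\asymp K_\Lambda$ and $|\partial_t^2K_\Lambda|\le CK_\Lambda$. This proves (\ref{WtoU}), and the lemma follows.
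\end{proof}

\section{Rate of convergence. Proof of Theorem \ref{thm1}}\label{S5}

It remains to show that $\lambda(\tau)$ converges, with a rate. Let $\cH$ and $X$ be the spaces of functions with $f(-y)=f(y)$ in $L^2(\omega/a_0)$ and in $\dot H^1(\R^n)$, respectively. On $X$ we use the inner product
\[
\langle f,g\rangle_X:=\int\omega\,\nabla f\cdot\nabla g=\langle(\gamma-L)f,g\rangle_{\cH}.
\]
Since $1/a_0\in L^{n/2}$, the embedding $X\subset\cH$ is compact. So $L$ is self-adjoint in $\cH$ with discrete spectrum, and its eigenspaces are orthogonal in $X$ as well.

\begin{lem}\label{spec}
The eigenvalues $1$ and $0$ of $L$ in $\cH$ are simple, with eigenfunctions $F^m$ and $Z$. All other eigenvalues are at most $-\nu$, for some $\nu=\nu(n,m)>0$.
\end{lem}

\begin{proof}
We decompose in spherical harmonics. Only even degrees occur.

\emph{Degree zero.} The positive function $F^m$ is the first eigenfunction. With $f:=F^{-(1-m)/2}$ we have
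\[
-\Delta Z=(\mu+2)f^{-\mu-3}(f-rf').
\]
Since $f$ is convex, the right side changes sign once, from positive to negative. Also $Z(0)>0$, while $Z$ is negative near infinity and tends to zero. So $Z$ first decreases and then increases, and it has exactly one zero. By Sturm's theorem it is the second radial eigenfunction.

\emph{Degree two.} Put $\mathcal Y:=-y_1\Phi_2=-y_1y_2\Phi'/r$, which belongs to $X$. The computation (\ref{LY}), with $\xi(z)=z$, gives $L\mathcal Y=-2a_0\Phi_{12}$. Now $-\Phi'/r$ is $1/n$ times the mean of $F$ over $B_r$, which is strictly decreasing. Hence $\Phi_{12}=y_1y_2(\Phi'/r)'/r>0$ in $Q$.

The first eigenfunction with angular part $y_1y_2/r^2$ is positive in $Q$. Testing the identity for $L\mathcal Y$ with it shows that its eigenvalue is negative. Higher degrees have smaller eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: modulation.} By Lemmas \ref{quasi} and \ref{tail}, as $\tau_0\to\infty$,
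\[
\cW^{\lambda(\tau_0)}\to\Phi,\qquad (y\cdot\nabla+\mu)\cW^{\lambda(\tau_0)}\to Z\qquad\mbox{in }X,
\]
uniformly for $|\tau-\tau_0|\le2$. Note that $\lambda\partial_\lambda\cW^\lambda=(y\cdot\nabla+\mu)\cW^\lambda$. So for each large integer $k$ there is a locally unique $\lambda_k=(1+o(1))\lambda(k)$ such that
\[
D_k:=\cW^{\lambda_k}(\cdot,k)-\Phi\perp Z\ \mbox{ in }X,\qquad \|D_k\|_X\to0.
\]

\emph{Step 2: one time step.} For $k\le\tau\le k+1$ put $D:=\cW^{\lambda_k}-\Phi$. By (\ref{ss}) and Lemma \ref{quasi},
\[
D_\tau=LD+\mathcal R,\qquad |\mathcal R|\le\varepsilon_k\,a_0|\Delta D|,\qquad \varepsilon_k\to0.
\]
The decay of $F$ ensures that $LD$ and $\mathcal R$ belong to $\cH$. Since $|y|^2/a_0$ is bounded, $\|\mathcal R\|_\cH\le C\varepsilon_k(\|LD\|_\cH+\|D\|_X)$. Testing with $(\gamma-L)D$ gives
\[
\frac d{d\tau}\|D\|_X^2+\|LD\|_\cH^2\le C\|D\|_X^2.
\]
Hence $\|D(\tau)\|_X\le C\|D_k\|_X$ and $\int_k^{k+1}\|\mathcal R\|_\cH^2\le C\varepsilon_k^2\|D_k\|_X^2$. The same energy estimate, applied to $D-e^{(\tau-k)L}D_k$, yields
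\[
\|D(k+1)-e^LD_k\|_X\le C\varepsilon_k\|D_k\|_X.
\]
As $e^LD_k\perp Z$, the choice of $\lambda_{k+1}$ gives
\begin{equation}\label{step}
\Big|\ln\frac{\lambda_{k+1}}{\lambda_k}\Big|+\|D_{k+1}-e^LD_k\|_X\le C\varepsilon_k\|D_k\|_X.
\end{equation}

\emph{Step 3: decay.} Write $D_k=D_k^++D_k^-$, where $D_k^+$ is the component along $F^m$. Suppose that $\|D_k^+\|_X>\|D_k^-\|_X$ for some large $k$. By (\ref{step}) and Lemma \ref{spec}, this inequality persists, and $\|D_k^+\|_X$ at least doubles at each later step. This contradicts $D_k\to0$.

So $\|D_k^+\|_X\le\|D_k^-\|_X$ for all large $k$. Then (\ref{step}) gives $\|D_{k+1}^-\|_X\le(e^{-\nu}+o(1))\|D_k^-\|_X$. Thus $\|D_k\|_X\le Ce^{-\nu k/2}$, and $\lambda_k$ converges at the same rate to some $\lambda>0$. With this $\lambda$ and $D:=\cW^\lambda-\Phi$ we obtain
\[
\|D(\tau)\|_X\le Ce^{-\nu\tau/2}.
\]

\emph{Step 4: relative error.} The gradient of $D$ is bounded. So Sobolev's inequality and interpolation give $\|D\|_\infty\le Ce^{-\delta_1\tau}$, with $\delta_1=\delta_1(n,m)>0$.

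By Lemma \ref{tail}, $|y|^{n-2}D$ differs from its limit at infinity by at most $C|y|^{-2}$. Hence, for every $A\ge2$,
\[
\sup_{\R^n}\frac{|D|}{\Phi}\le C\big(A^{n-2}e^{-\delta_1\tau}+A^{-2}\big).
\]
Taking $A=e^{\delta_1\tau/n}$ and using (\ref{WtoU}), we get
\[
|u/U_{\lambda,T}-1|\le C(T-t)^{\delta_1/n}
\]
for $t$ close to $T$. On the rest of $[T/2,T)$ the quotient is bounded by Lemma \ref{tail}.
\end{proof}

\end{document}
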